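\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\uB}{u^{\mathrm{B}}}
\newcommand{\uZD}{u^{\mathrm{ZD}}}
\newcommand{\tuZD}{\widetilde{u}^{\mathrm{ZD}}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\osc}{\ee^{-\ii h/\epsilon}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Benjamin-Ono equation in the zero-dispersion limit for $H^1$ initial data: dispersive shock waves with any number of phases}
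\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The leading-order behavior of the solution of the Benjamin-Ono equation with small dispersion $\epsilon$ is determined for every real initial datum in $H^1(\R)$. At each positive time, the difference between the solution and an explicit modulated multi-phase wave tends to zero almost everywhere and strongly in $L^2(\R)$, whatever the number of phases. For data in $H^s(\R)$ the convergence is locally uniform off the caustics if $s>\frac32$, and the error is $\mathcal{O}(\epsilon)$ if $s>\frac72$. The exponents $1$ and $\frac32$ and the order $\epsilon$ cannot be improved. Blackstone, Gassot, G\'erard, and Miller obtained these asymptotics for rational data, with $L^2$ convergence when at most one phase is present, and left the removal of both restrictions open.
\end{abstract}

\noindent\textbf{Key words.} Benjamin-Ono equation, zero-dispersion limit, Wiener-Hopf factorization, stationary phase.

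\noindent\textbf{AMS subject classifications.} 35C20, 35Q51, 41A60, 47B35.

\section{Introduction}

\subsection{Background: weak and strong descriptions of dispersive shock waves}
The solution of the inviscid Burgers equation
\begin{equation}\label{eq:Burgers}
\uB_t+2\uB\uB_x=0,\qquad \uB(0,x)=u_0(x),
\end{equation}
becomes multivalued once its characteristics cross. If a small dispersive term is added, the solution stays single-valued and develops a zone of fast oscillations, called a dispersive shock wave. Whitham's theory \cite{Whitham} predicts that this zone is filled by periodic or multi-phase waves with slowly varying parameters.

Rigorous results come in two strengths. A weak limit identifies the local mean of the oscillations, while strong asymptotics also locate the individual crests. For the Korteweg-de Vries equation, the weak limit is due to Lax and Levermore \cite{LL}. The oscillations were described by Venakides \cite{Venakides} and by Deift, Venakides, and Zhou \cite{DVZ}, for special classes of data.

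\subsection{The Benjamin-Ono equation}
This paper concerns the initial-value problem
\begin{equation}\label{eq:BO}
u_t+(u^2)_x=\epsilon\,\partial_x|D_x|u,\qquad u(0,x;\epsilon)=u_0(x),\qquad x\in\R,\quad\epsilon>0,
\end{equation}
where $|D_x|$ is the Fourier multiplier $|\xi|$. Throughout, $u_0\in H^1(\R)$ is real-valued and independent of $\epsilon$. The problem is globally well-posed in $H^1(\R)$ \cite{Tao}, and the $L^2$ norm is conserved.

The multi-phase solutions of \eqref{eq:BO} were put in the following form by Dobrokhotov and Krichever \cite{DK}. Let $R=(R_0,\dots,R_{2J})$ with $R_0<\dots<R_{2J}$, and let $\vartheta\in(\R/2\pi\mathbb{Z})^J$. For $1\le j\le J$, put $\kappa_j:=R_{2j-1}-R_{2j}$ and define $\gamma_j>0$ by
\begin{equation}\label{eq:gamma}
\gamma_j^2:=\frac{R_{2j}-R_0}{R_{2j-1}-R_0}\cdot
\frac{\prod_{k\ne j}|R_{2j-1}-R_{2k-1}|\,|R_{2j}-R_{2k}|}{\prod_{k}|R_{2j}-R_{2k-1}|\,|R_{2j-1}-R_{2k}|},
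\end{equation}
with $k$ running from $1$ to $J$. Let $\mathbf{M}$ be the $J\times J$ matrix with entries $\gamma_j\ee^{\ii\vartheta_j}\delta_{jk}+(R_{2j-1}-R_{2k})^{-1}$, and set
\begin{equation}\label{eq:U}
\U(R,\vartheta):=R_0+\sum_{j=1}^J\kappa_j-2\Im\sum_{j=1}^J\kappa_j\frac{\partial}{\partial\vartheta_j}\log\det\mathbf{M}.
\end{equation}
Exact solutions are obtained by taking $R$ constant and $\epsilon\vartheta_j=\kappa_jx-(R_{2j-1}^2-R_{2j}^2)t+\mathrm{const}$. For $J=0$ we have $\U=R_0$, and for $J=1$,
\begin{equation}\label{eq:U1}
\U=R_0+\frac{(R_2-R_1)(1-r^2)}{1+r^2-2r\cos\vartheta_1},\qquad r=\sqrt{\frac{R_1-R_0}{R_2-R_0}}.
\end{equation}

The weak limit of the solution of \eqref{eq:BO} is the alternating sum of the branches of the solution of \eqref{eq:Burgers}. This was found by Miller and Xu \cite{MX}. G\'erard \cite{GerardZD} proved it for general decaying $C^1$ data by means of his explicit formula \cite{GerardEF}. Further results on the weak limit cover rougher data \cite{Chen}, periodic data \cite{Gassot,Maehlen}, and the Benjamin-Ono hierarchy \cite{GH}.

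Strong asymptotics were studied for soliton ensembles in \cite{BGM}. They were established for the Cauchy problem by Blackstone, Gassot, G\'erard, and Miller \cite{BGGM}, whose paper is the starting point of this one. Their data are rational with simple poles, so that the solution is given by a ratio of determinants of contour integrals \cite{BGGM2}. They show that $u$ is within $\mathcal{O}(\epsilon)$ of a modulated wave \eqref{eq:U}, provided the characteristic equation has no multiple root, real or complex. They also prove convergence in $L^2(\R)$ at times when at most one phase is present. Neighborhoods of the caustics are treated in \cite{BMM}, again for rational data; see \cite{GGM} for a recent survey.

Two questions are left open in \cite[Section 1.3]{BGGM}: whether the asymptotics hold for data that are not rational, and whether $L^2$ convergence persists with several phases. As explained there, a density argument cannot settle the first, because a change of order $\epsilon$ in $u_0$ shifts the phases by order one. We answer both questions affirmatively. To our knowledge, neither had been resolved.

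\subsection{Main result: strong zero-dispersion asymptotics for general data}
For $t>0$ and $x\in\R$, put
\[
X(y):=y+2tu_0(y),\qquad h(y):=\frac{(y-x)^2}{4t}+\int_0^yu_0(\tau)\,\dd\tau .
\]
Since $2th'=X-x$, the critical points of $h$ are the feet of the characteristics through $(t,x)$.

\begin{definition}[Regular points]
A point $(t,x)$ with $t>0$ is \emph{regular} if at every real solution $y$ of $X(y)=x$ the derivative $u_0'(y)$ exists, $X'(y)\neq0$, and
\begin{equation}\label{eq:Lebesgue}
\lim_{r\to0}\frac1r\int_{-r}^r|u_0'(y+\tau)-u_0'(y)|^2\,\dd\tau=0.
\end{equation}
\end{definition}

For each $t>0$, the point $(t,x)$ is regular for almost every $x$. Indeed, \eqref{eq:Lebesgue} holds for almost every $y$, and the locally absolutely continuous function $X$ maps null sets and the set $\{X'=0\}$ to null sets. If $u_0\in C^1$, the points that are not regular form the \emph{caustic locus} $\mathcal{C}$, on which $X-x$ has a real zero with $X'=0$.

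At a regular point the zeros of $X-x$ are isolated sign changes in a compact set. Their number is therefore finite and odd, and we label them $y_0>y_1>\dots>y_{2J}$, with $J=J(t,x)$. The sign of $h''(y_k)$ is $(-1)^k$. The branches of the solution of \eqref{eq:Burgers} are
\[
\uB_k:=u_0(y_k)=\frac{x-y_k}{2t},\qquad \uB:=(\uB_0,\dots,\uB_{2J}),\qquad \uB_0<\dots<\uB_{2J}.
\]
As in \cite{BGGM}, we divide out the real zeros by setting
\[
Q(y):=\prod_{k=0}^{2J}(y-y_k),\qquad g(y):=\frac{X(y)-x}{Q(y)}.
\]
The function $g$ is continuous and positive, and $g(y)=y^{-2J}(1+\mathcal{O}(y^{-1}))$ at infinity. For $r>0$ and $1\le j\le J$, define
\begin{gather}
\Phi_r(y):=-\frac{J\pi}{2}+\frac1{2\pi}\int_r^\infty\ln\frac{g(y-\tau)}{g(y+\tau)}\,\frac{\dd\tau}{\tau},\label{eq:Phi}\\
\theta_j:=h(y_{2j-1})-h(y_{2j}),\qquad \varphi_j^r:=\frac\pi2+\Phi_r(y_{2j-1})-\Phi_r(y_{2j}).\label{eq:phases}
\end{gather}
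We write $\Phi_0(y_k)$ and $\varphi_j^0$ for the limits as $r\to0$, when these exist.

\begin{definition}[Zero-dispersion approximation]
At a regular point, set
\[
\tuZD(t,x;\epsilon):=\U\big(\uB,\theta/\epsilon+\varphi^{\sqrt\epsilon}\big).
\]
If all the limits $\Phi_0(y_k)$ exist, set also
\[
\uZD(t,x;\epsilon):=\U\big(\uB,\theta/\epsilon+\varphi^{0}\big).
\]
\end{definition}

\begin{remark}
The function $\uZD$ is the profile of \cite{BGGM}. In the general formula of that paper, $\log\det\mathbf{M}$ is differentiated by $\epsilon\partial_x$. Since $\partial_x\theta_j=\uB_{2j-1}-\uB_{2j}$, this gives \eqref{eq:U} together with derivatives of the slow parameters, which contribute $\mathcal{O}(\epsilon)$ for rational data. We omit those terms, as is done in the one-phase formula of \cite{BGGM}.
\end{remark}

\begin{theorem}[Strong zero-dispersion asymptotics]\label{thm:main}
Let $u_0\in H^1(\R)$ be real-valued, and let $\epsilon\to0$.
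\begin{enumerate}
\item[(a)] At every regular point, $u-\tuZD\to0$.
\item[(b)] For every $t>0$ and almost every $x$, $\uZD$ is defined and $u-\uZD\to0$.
\item[(c)] If $u_0\in C^1$, the convergence in \textup{(a)} is uniform on compact subsets of $\{t>0\}\setminus\mathcal{C}$. If $u_0'$ is locally H\"older continuous, in particular if $u_0\in H^s(\R)$ with $s>\frac32$, then also $u-\uZD\to0$ uniformly on these sets.
\item[(d)] If $u_0\in H^s(\R)$ with $s>\frac72$, then, uniformly on the same sets,
\[
u(t,x;\epsilon)=\uZD(t,x;\epsilon)+\mathcal{O}(\epsilon).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Convergence in $L^2$]\label{cor:L2}
For every real-valued $u_0\in H^1(\R)$ and every $t>0$,
\[
\lim_{\epsilon\to0}\|u(t,\cdot\,;\epsilon)-\uZD(t,\cdot\,;\epsilon)\|_{L^2(\R)}=0 .
\]
\end{corollary}

In the corollary, $J(t,\cdot)$ need not even be bounded. For rational data, part (d) recovers the main theorem of \cite{BGGM} and shows that multiple complex roots need not be excluded. The next statement marks the limits of any improvement.

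\begin{proposition}[Sharpness]\label{prop:sharp}\leavevmode
\begin{enumerate}
\item[(i)] There is a real $u_0\in\bigcap_{s<1}H^s(\R)$ such that infinitely many characteristics pass through every $(t,x)$ with $t>0$. The profile is then defined nowhere.
\item[(ii)] There are a real $u_0\in H^{3/2}(\R)\cap C^1$ and a point $(t,x)\notin\mathcal{C}$ with $J=1$ such that $u-\U(\uB,\theta_1/\epsilon+\varphi_*)$ fails to tend to zero for every constant $\varphi_*$.
\item[(iii)] In Theorem~\ref{thm:main}\textup{(d)}, $\mathcal{O}(\epsilon)$ can be replaced by $o(\epsilon)$ only if $u_0=0$.
\end{enumerate}
\end{proposition}

\begin{remark}
We do not claim that the exponent $\frac72$ is optimal. We also do not treat the pointwise behavior on $\mathcal{C}$, or absolutely continuous data that lie outside $H^1(\R)$.
\end{remark}

\subsection{Plan of the paper}
In Section~\ref{sec:solution} we turn G\'erard's formula into an equation $(h'+\ii\epsilon\partial_y)m=n$ on the real line, where $m$ is holomorphic in the upper half-plane and $n$ in the lower one. Section~\ref{sec:profile} characterizes $\U$ by $J+1$ linear conditions on a polynomial of degree $J+1$. In Section~\ref{sec:reduction}, a Wiener-Hopf factorization of $g$ shows that $n$ is an explicit function times a polynomial of degree at most $J+1$, up to a small remainder. In Section~\ref{sec:stationary} we show by stationary phase that this polynomial nearly satisfies the linear conditions, which proves Theorem~\ref{thm:main}. No contour is deformed, and the phase $h/\epsilon$ is always that of the given datum. Corollary~\ref{cor:L2} is proved in Section~\ref{sec:L2}, and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}.

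\section{The solution of Benjamin-Ono with $H^1$ initial data}\label{sec:solution}

\subsection{Notation and three estimates}
We write $D=-\ii\partial_y$, $\widehat f(\xi)=\int\ee^{-\ii y\xi}f(y)\,\dd y$, and $\|\cdot\|_p$ for the $L^p$ norm. The spectrum of $f$ is the support of $\widehat f$. Let $L^2_\pm$ be the spaces of $L^2$ functions with spectrum in $\{\pm\xi\ge0\}$, and let $\Pi_\pm$ be the orthogonal projections onto them. Let $\mathcal{A}$ be the algebra of bounded continuous functions on $\R$ that extend to bounded holomorphic functions on the upper half-plane. Its elements have spectrum in $[0,\infty)$.

Unless stated otherwise, $(t,x)$ is a fixed regular point, $0<\epsilon\le1$, and constants $C$ depend only on $u_0,t,x$. Put
\[
\sigma:=\sqrt\epsilon,\qquad \rho(y):=\min_k|y-y_k|,\qquad A:=4(1+|x|+2t\|u_0\|_\infty),
\]
so that $|y_k|\le A/4-1$, and
\[
\omega(r):=\max_k\sup_{0<r'\le r}\Big(\frac1{r'}\int_{-r'}^{r'}|h''(y_k+\tau)-h''(y_k)|^2\,\dd\tau\Big)^{1/2}.
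\]
The function $\omega$ is bounded and tends to $0$ with $r$, and
\begin{equation}\label{eq:Taylor}
|h'(y_k+\tau)-\tau h''(y_k)|\le|\tau|\,\omega(|\tau|).
\end{equation}
Moreover, for all $r>0$,
\begin{equation}\label{eq:basic}
C^{-1}\rho\le|h'|\le C\rho,\qquad \int_{\rho<r}|h''|^2\,\dd y\le Cr,\qquad \int_\R\frac{1+|h''|}{(\rho+r)^2}\,\dd y\le\frac Cr .
\end{equation}
The third bound follows from the second by a dyadic decomposition.

The first estimate is an elementary case of Calder\'on's commutator inequality \cite{Calderon}.

\begin{lemma}\label{lem:Hankel}
If $b\in H^1(\R)$ and $m\in\mathcal{A}$, then $\Pi_-(bm)\in H^1(\R)$ and $\|(\Pi_-(bm))'\|_2\le\|b'\|_2\|m\|_\infty$.
\end{lemma}

\begin{proof}
For $F\in L^2_+$, Plancherel's theorem gives
\[
\mathcal{N}(F)^2:=\frac1{2\pi}\int_0^\infty\frac{|\widehat F(\xi)|^2}{\xi^2}\,\dd\xi=4\int_0^\infty\!\!\int_\R|F(y+\ii\eta)|^2\,\eta\,\dd y\,\dd\eta .
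\]
Let $\widehat\phi\in C_c^\infty(0,\infty)$. The second expression shows that $\mathcal{N}(m\phi')\le\|m\|_\infty\mathcal{N}(\phi')=\|m\|_\infty\|\phi\|_2$. Hence
\[
\Big|\int\phi'\,\Pi_-(bm)\Big|=\Big|\int b\,m\phi'\Big|\le\|b'\|_2\,\mathcal{N}(m\phi')\le\|b'\|_2\|m\|_\infty\|\phi\|_2,
\]
and the claim follows by duality.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $I$ be an interval and $r>0$. Let $F$ be bounded on $I$ with $F'\in L^2(I)$, and let $\psi\in L^2_-$. Integrals over unbounded intervals are understood as improper, and the norms of $F$ are taken over $I$.
\begin{enumerate}
\item[(a)] If $\rho\ge r$ on $I$, then $|\int_I\osc F|\le C\epsilon\,(r^{-1}\|F\|_\infty+r^{-1/2}\|F'\|_2)$.
\item[(b)] For every $I$, $|\int_I\osc F|\le C\sigma\,(\|F\|_\infty+\sigma^{1/2}\|F'\|_2)$.
\item[(c)] If $\rho\ge r$ and $h'>0$ on $I$, then $|\int_I\osc\psi|\le C\sigma r^{-1/2}\|\psi\|_2$.
\end{enumerate}
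\end{lemma}

\begin{proof}
It suffices to treat bounded $I$, since (a) and (c) with large $r$ give convergence at infinity. For (a), integrate by parts once and use \eqref{eq:basic} and the Cauchy-Schwarz inequality. For (b), estimate the integral over $\{\rho<\sigma\}$ trivially and use (a) on the rest.

For (c), let $\phi=1_I\osc$ and $\xi\ge0$. On $I$ we have $h'+\epsilon\xi\ge C^{-1}(\rho+r+\epsilon\xi)$. One integration by parts and \eqref{eq:basic} give
\[
|\widehat\phi(\xi)|\le\frac{C\epsilon}{r+\epsilon\xi}+\epsilon\int_I\frac{|h''|\,\dd y}{(h'+\epsilon\xi)^2}\le\frac{C\epsilon}{r+\epsilon\xi}.
\]
Thus $\|\Pi_+\phi\|_2^2\le C\epsilon/r$, while $\int\phi\psi=\int(\Pi_+\phi)\psi$.
\end{proof}

Where $h'<0$, the symbol $h'-\epsilon\xi$ does not vanish for $\xi\ge0$. This gives a pointwise bound.

\begin{lemma}\label{lem:elliptic}
Let $f\in\mathcal{A}$ satisfy $(h'-\epsilon D)f=q_1+q_2$ with $q_1\in L^\infty$ and $q_2\in L^2$. If $h'(y)<0$ and $\rho(y)\ge\sigma$, then
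\[
|f(y)|\le C\Big(\frac{\|q_1\|_\infty}{\rho(y)}+\frac{\|q_2\|_2}{\sigma\rho(y)^{1/2}}+\frac{\sigma\|f\|_\infty}{\rho(y)}\Big).
\]
\end{lemma}

\begin{proof}
Fix $\mathcal{K}$ such that $\widehat{\mathcal{K}}$ is smooth, equals $(1+\xi)^{-1}$ for $\xi\ge-\frac14$, and vanishes for $\xi\le-\frac12$. Then $(1+|\tau|)^l\mathcal{K}(\tau)\in L^2$ for every $l$. With $a:=-h'(y)>0$, the equation reads
\[
(a+\epsilon D)f=(h'-h'(y))f-q_1-q_2 .
\]
Since $f$ has spectrum in $[0,\infty)$, it follows that
\[
f(y)=\frac1a\int_\R\mathcal{K}(\tau)\,\big[(h'-h'(y))f-q_1-q_2\big](y-\epsilon\tau/a)\,\dd\tau .
\]
The contributions of $q_1$ and $q_2$ are at most $Ca^{-1}\|q_1\|_\infty$ and $C(a\epsilon)^{-1/2}\|q_2\|_2$. By \eqref{eq:basic},
\[
|h'(y-v)-h'(y)|\le C|v|^{1/2}(\rho(y)+|v|)^{1/2}.
\]
As $a$ is comparable to $\rho(y)\ge\sigma$, this is at most $C\sigma(1+|\tau|)$ for $v=\epsilon\tau/a$. The lemma follows.
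\end{proof}

\subsection{The explicit formula on the real axis}
G\'erard's formula holds for real data in $L^2\cap L^\infty$; see \cite{GerardEF}, and \cite[Section 2]{GerardZD} for the present normalization. It states that for $\Im z>0$ there is a unique $\phi\in L^2_+$ with
\[
(\ii\partial_\xi-2t\epsilon\xi-z)\widehat\phi+2t\,\widehat{u_0\phi}=\widehat{u_0}\quad\text{on }(0,\infty),
\]
and that the holomorphic extension of $\Pi_+u(t,\cdot\,;\epsilon)$ is given by $\Pi_+u(t,z)=\widehat\phi(0^+)/(2\pi\ii)$. We account for the jump of $\widehat\phi$ at the origin and put $f=-2t\phi$. This gives the following identity of distributions on $\R$:
\begin{equation}\label{eq:resolvent}
\Big(\frac{y-z}{2t}-\epsilon D\Big)f+\Pi_+\big(u_0(1+f)\big)=\Pi_+u(t,z).
\end{equation}
We regard \eqref{eq:resolvent} as a differential equation with integrating factor $\osc$, as is done for rational data in \cite{BGGM2}. The basic identity is
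\begin{equation}\label{eq:factor}
\ii\epsilon\,(\osc f)'=\osc\,(h'-\epsilon D)f .
\end{equation}
Since $u(t,\cdot\,;\epsilon)\in H^1$, the function $\Pi_+u(t,z)$ is continuous up to the real axis. We put
\[
\lambda:=\Pi_+u(t,x),\qquad\text{so that}\qquad u(t,x;\epsilon)=2\Re\lambda .
\]

\begin{proposition}\label{prop:real}
There are a number $c\ge0$ and a function $f\in\mathcal{A}\cap C^1$ tending to $0$ at $\pm\infty$, such that $m:=c+f$ is not identically zero and
\begin{equation}\label{eq:main}
(h'-\epsilon D)m=n,\qquad n:=c\Big(\frac{y-x}{2t}+\lambda\Big)+\Pi_-(u_0m).
\end{equation}
\end{proposition}

\begin{proof}
In this proof $\epsilon$ is fixed and constants may depend on it. Let $f_\eta$ be the solution of \eqref{eq:resolvent} for $z=x+\ii\eta$, $0<\eta\le1$. Then
\begin{equation}\label{eq:eta}
(h'-\epsilon D)f_\eta=q_\eta+\frac{\ii\eta}{2t}f_\eta,\qquad q_\eta:=\Pi_+u(t,z)-u_0+\Pi_-\big(u_0(1+f_\eta)\big).
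\end{equation}
By \eqref{eq:factor}, the $L^2$ function $\osc f_\eta$ has derivative in $L^2+L^\infty$. It is therefore uniformly continuous and tends to zero at infinity. Hence $f_\eta\in\mathcal{A}$, and $M_\eta:=\|1+f_\eta\|_\infty\ge1$. Lemma~\ref{lem:Hankel} gives $\|q_\eta\|_\infty+\|q_\eta'\|_2\le CM_\eta$, uniformly in $\eta$. By \eqref{eq:eta}, the functions $f_\eta/M_\eta$ are locally equicontinuous.

They also decay uniformly. For $y<-A$, Lemma~\ref{lem:elliptic} gives $|f_\eta(y)|\le CM_\eta/|y|$. For $y>A$, we integrate \eqref{eq:eta} from $+\infty$ and apply Lemma~\ref{lem:osc}(a):
\[
|f_\eta(y)|=\frac1\epsilon\Big|\int_y^\infty\ee^{-\ii h(\tau)/\epsilon}\,\ee^{-\eta(\tau-y)/(2t\epsilon)}q_\eta(\tau)\,\dd\tau\Big|\le CM_\eta\,y^{-1/2}.
\]
Along a sequence $\eta\to0$ we thus have $1/M_\eta\to c$ and $f_\eta/M_\eta\to f$ uniformly on $\R$, with $\|c+f\|_\infty=1$. Dividing \eqref{eq:eta} by $M_\eta$ and passing to the limit gives
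\begin{equation}\label{eq:q}
(h'-\epsilon D)f=c(\lambda-u_0)+\Pi_-(u_0m).
\end{equation}
This is \eqref{eq:main}. Its right-hand side is continuous, so $f\in C^1$.
\end{proof}

For each $\epsilon$ we fix such a pair $(c,f)$ and put $M:=\|m\|_\infty>0$. The pair may be multiplied by any positive number. We will see that $c>0$ when $\epsilon$ is small.

\section{Multi-phase profiles and polynomial interpolation}\label{sec:profile}
The description of $\U$ below is a form of the construction in \cite{DK}, which is based on a rational curve with double points. We prove the facts that we need directly.

Fix $R_0<\dots<R_{2J}$ and let $T(w):=\prod_k(w-R_k)$. For a polynomial $S$, put
\[
[S]_k:=S(R_k)\,|T'(R_k)|^{-1/2},\qquad S^*(w):=\overline{S(\overline w)}.
\]
Given $\zeta\in\mathbb{C}^J$, consider the $J+1$ linear conditions
\begin{equation}\label{eq:conditions}
[S]_0=0,\qquad [S]_{2j}=\zeta_j[S]_{2j-1},\quad j=1,\dots,J .
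\end{equation}

\begin{lemma}\label{lem:unique}
If $|\zeta_j|\le1$ for all $j$, then no nonzero polynomial of degree at most $J$ satisfies \eqref{eq:conditions}.
\end{lemma}

\begin{proof}
Let $S$ satisfy \eqref{eq:conditions} with $\deg S\le J$. Partial fractions give $SS^*/T=\sum_k(-1)^k|[S]_k|^2/(w-R_k)$. The left-hand side vanishes at $R_0$, so
\[
\sum_{j=1}^J|[S]_{2j-1}|^2\Big(\frac1{R_{2j-1}-R_0}-\frac{|\zeta_j|^2}{R_{2j}-R_0}\Big)=0 .
\]
Each factor in parentheses is positive. Hence $S$ vanishes at all $2J+1$ points $R_k$, and $S=0$.
\end{proof}

Consequently \eqref{eq:conditions} has a unique monic solution $S_\zeta$ of degree $J+1$. Its coefficients are continuous in $(R,\zeta)$ and rational in $\zeta$, with no poles on the closed unit polydisc. The same holds for $\pi_l(R,\zeta)$, the sum of the $l$th powers of the roots of $S_\zeta$.

\begin{proposition}[Trace formul\ae]\label{prop:trace}
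Let $\zeta_j=\ee^{-\ii\vartheta_j}$. Then $\mathbf{M}$ is invertible,
\begin{equation}\label{eq:trace}
\U(R,\vartheta)^l=2\Re\pi_l(R,\zeta)-\sum_{k=0}^{2J}R_k^l\qquad\text{for }l=1,2,
\end{equation}
and
\begin{equation}\label{eq:amplitude}
R_0\le\U(R,\vartheta)\le R_0+4(R_{2J}-R_0).
\end{equation}
\end{proposition}

\begin{proof}
The case $J=0$ is trivial, so let $J\ge1$. A polynomial of degree at most $J+1$ that vanishes at $R_0$ can be written uniquely as
\[
S(w)=\Big(v_0-\sum_{k=1}^J\frac{v_k}{w-R_{2k}}\Big)\prod_{k=0}^J(w-R_{2k}).
\]
The $j$th condition in \eqref{eq:conditions} becomes $\widetilde\gamma_j\zeta_j^{-1}v_j+\sum_{k\geq1}v_k/(R_{2j-1}-R_{2k})=v_0$, where
\[
\widetilde\gamma_j:=-\frac{|T'(R_{2j-1})|^{1/2}}{|T'(R_{2j})|^{1/2}}\cdot\frac{\prod_{0\le k\le J,\,k\ne j}(R_{2j}-R_{2k})}{\prod_{0\le k\le J}(R_{2j-1}-R_{2k})}.
\]
The two factors with the same index $k\ne j$ have equal signs, so $\widetilde\gamma_j>0$. Squaring gives \eqref{eq:gamma}, so $\widetilde\gamma_j=\gamma_j$. Thus \eqref{eq:conditions} reads $\mathbf{M}\mathbf{v}=v_0\mathbf{1}$, with $\mathbf{v}=(v_1,\dots,v_J)^\top$ and $\mathbf{1}=(1,\dots,1)^\top$. Taking $v_0=0$, Lemma~\ref{lem:unique} shows that $\mathbf{M}$ is invertible. Taking $v_0=1$ gives
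\[
\pi_1=\sum_{k=0}^JR_{2k}+\mathbf{1}^\top\mathbf{M}^{-1}\mathbf{1}.
\]
Next, $\operatorname{diag}(R_{2j-1})\mathbf{M}-\mathbf{M}\operatorname{diag}(R_{2j})=\operatorname{diag}(\kappa_j\gamma_j\ee^{\ii\vartheta_j})+\mathbf{1}\mathbf{1}^\top$. Multiplying by $\mathbf{M}^{-1}$ and taking the trace, we get
\[
\sum_j\kappa_j=-\ii\sum_j\kappa_j\partial_{\vartheta_j}\log\det\mathbf{M}+\mathbf{1}^\top\mathbf{M}^{-1}\mathbf{1}.
\]
Hence $\U=R_0-\sum_j\kappa_j+2\Re(\mathbf{1}^\top\mathbf{M}^{-1}\mathbf{1})$, which is \eqref{eq:trace} for $l=1$.

Now let $\mathcal{F}:=S_\zeta S_\zeta^*/T$. Since $|\zeta_j|=1$, its residues at $R_{2j}$ and $R_{2j-1}$ are opposite, and the former is nonnegative. Therefore, for $w\notin[R_1,R_{2J}]$,
\[
\mathcal{F}(w)=w-\U+\int\frac{\mu(\tau)\,\dd\tau}{(w-\tau)^2},\qquad \mu:=\sum_j|[S_\zeta]_{2j}|^2\,1_{(R_{2j-1},R_{2j})}\ge0 .
\]
It follows that $\log(\mathcal{F}/w)=-\U/w-\U^2/(2w^2)+\mathcal{O}(w^{-3})$ at infinity. Expanding the same logarithm in terms of the roots of $S_\zeta$, $S_\zeta^*$, and $T$ gives \eqref{eq:trace} for $l=2$.

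Finally, $\mathcal{F}(R_0)=0$ means that $\U-R_0=\int\mu(\tau)(\tau-R_0)^{-2}\,\dd\tau\ge0$. At $w=R_0+3(R_{2J}-R_0)$ we have $\mathcal{F}(w)\ge0$, and $w-\tau\ge2(\tau-R_0)$ on the support of $\mu$. Hence $0\le3(R_{2J}-R_0)-\frac34(\U-R_0)$.
\end{proof}

We return to the variable $y=x-2tw$, with $R=\uB$. For a polynomial $P(y)$, write $[P]_k:=P(y_k)|Q'(y_k)|^{-1/2}$, and let $\|P\|$ be the largest modulus of its coefficients.

\begin{corollary}\label{cor:stable}
There are $\eta_0,C>0$, independent of $\vartheta$, with the following property. Suppose that $P=cy^{J+1}-py^J+\cdots$ is a nonzero polynomial with $c\ge0$, and that
\begin{equation}\label{eq:approx}
|[P]_0|+\sum_{j=1}^J\big|[P]_{2j}-\ee^{-\ii\vartheta_j}[P]_{2j-1}\big|\le\eta\|P\|,\qquad \eta\le\eta_0 .
\end{equation}
Then $\|P\|\le Cc$, and $\big|x+\sum_ky_k-2\Re(p/c)-2t\,\U(\uB,\vartheta)\big|\le C\eta$.
\end{corollary}

\begin{proof}
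Let $\zeta_j=\ee^{-\ii\vartheta_j}$ and $P_\zeta(y):=(-2t)^{J+1}S_\zeta((x-y)/(2t))$. This polynomial is monic and satisfies \eqref{eq:approx} with $\eta=0$. By \eqref{eq:trace}, the sum $p_\zeta$ of its roots satisfies $x+\sum_ky_k-2\Re p_\zeta=2t\,\U$. The difference $P-cP_\zeta$ has degree at most $J$. Lemma~\ref{lem:unique} and the compactness of the torus give $\|P-cP_\zeta\|\le C\eta\|P\|$, and both claims follow.
\end{proof}

\section{Reduction to a polynomial}\label{sec:reduction}

\subsection{Factorization of the symbol}
Consider the bounded continuous function
\[
L(y):=\ln\big((1+y^2)^Jg(y)\big).
\]
Its projection $\Pi_-L$ is used in \cite[Section 6.4]{BGGM} to rewrite the phase corrections. Here it provides a Wiener-Hopf factorization. Since
\[
\ee^{L}=\Big(1+\frac{2tu_0}{y-x}\Big)\frac{(y-x)(1+y^2)^J}{Q},
\]
we have
\begin{equation}\label{eq:beta}
yL-\beta\in H^1(|y|>A/2),\qquad\beta:=\sum_ky_k-x .
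\end{equation}
Near the points $y_k$ the derivative $L'$ need not be square integrable, so we modify $L$ there.

\begin{lemma}\label{lem:regularize}
For small $\epsilon$ there is a real $\tL\in H^1(\R)$, equal to $L$ on $\{\rho\ge\sigma\}$, such that
\[
\delta:=\|L-\tL\|_\infty+\sigma^{1/2}\big(1+\|\tL'\|_2\big)\longrightarrow0\qquad(\epsilon\to0).
\]
If $L\in H^1(\R)$, one may take $\tL=L$.
\end{lemma}

\begin{proof}
On each interval $[y_k-\sigma,y_k+\sigma]$, let $\tL$ be the affine function that agrees with $L$ at the endpoints. By continuity of $L$, both $\|L-\tL\|_\infty$ and $\sigma\int_{\rho<\sigma}|\tL'|^2$ tend to zero. For $y=y_k+\tau$ with $\tau$ small, $L'=h''/h'-1/\tau+\mathcal{O}(1)$. By \eqref{eq:Taylor},
\[
|L'(y)|\le C\,\frac{|h''(y)-h''(y_k)|+\omega(|\tau|)}{|\tau|}+C .
\]
Also $L'\in L^2$ away from the $y_k$. Summing over dyadic intervals gives
\[
\sigma\int_{\rho>\sigma}|L'|^2\,\dd y\le C\sum_{i\ge0}2^{-i}\omega(2^{i+1}\sigma)^2+C\sigma,
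\]
which tends to zero by dominated convergence. The last assertion is clear.
\end{proof}

Define
\[
E:=\exp(\Pi_-\tL),\qquad b:=E^{-1}-1,\qquad G:=\frac{E}{2t\,(y-\ii)^J}.
\]
The functions $\overline E$ and $\overline E^{\,-1}$ belong to $\mathcal{A}$, and $b\in H^1\cap L^2_-$. Since $|E|^2=\ee^{\tL}$,
\begin{equation}\label{eq:E}
\|E^{\pm1}\|_\infty\le C,\qquad\|E'\|_2+\|b'\|_2\le C\delta\sigma^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:E}\leavevmode
\begin{enumerate}
\item[(a)] There is a number $\beta_-$ with $2\Re\beta_-=\beta$ such that $|\beta_-|+\|y(E^{\pm1}-1)\mp\beta_-\|_{H^1(|y|>A)}\le C$.
\item[(b)] For each $k$,
\[
G(y_k)\,|h''(y_k)|^{-1/2}=|2tQ'(y_k)|^{-1/2}\,\ee^{-\ii\Phi_\sigma(y_k)}\,(1+\mathcal{O}(\delta)).
\]
If $\tL=L$, this holds with $\Phi_0$ in place of $\Phi_\sigma$ and with no error term.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:beta}, the Fourier transform of $\tL$ lies in $H^1(-\infty,0)$. The jump formula at $\xi=0$ gives $y\Pi_-\tL=\beta_-+\Pi_-(y\tL-\beta)$ for a constant $\beta_-$. Adding the complex conjugate shows that $2\Re\beta_-=\beta$.

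To obtain uniform bounds, fix $\chi\in C_c^\infty(-3A/4,3A/4)$ equal to $1$ on $[-A/2,A/2]$. The function $(1-\chi)\tL$ does not depend on $\epsilon$, and the same jump formula applies to it. The function $\chi\tL$ is uniformly bounded, and
\[
\Pi_-(\chi\tL)(y)=\frac1{2\pi\ii}\int\frac{\chi(\tau)\tL(\tau)}{y-\tau}\,\dd\tau,\qquad|y|>A .
\]
Hence $\beta_-$ is bounded, and $y\Pi_-\tL-\beta_-$ is bounded in $H^1(|y|>A)$. Taylor's formula for the exponential gives (a).

(b) We have $2th''(y_k)=g(y_k)Q'(y_k)$ and $|2tG|^2=g\,\ee^{\tL-L}$, which gives the modulus. For the argument we use
\[
\Im\Pi_-\tL(y)=\frac1{2\pi}\int_0^\infty\frac{\tL(y+\tau)-\tL(y-\tau)}{\tau}\,\dd\tau
\]
and the identity, proved in \cite[Section 6.4]{BGGM} by differentiating in $y$,
\[
\frac1{2\pi}\int_0^\infty\ln\frac{1+(y+\tau)^2}{1+(y-\tau)^2}\,\frac{\dd\tau}\tau=\arctan y=\arg(y-\ii)+\frac\pi2 .
\]
If $\tL=L$, these give $\arg G=-\Phi_0$. In general, at $y=y_k$ the range $\tau<\sigma$ contributes $\mathcal{O}(\sigma^{1/2}\|\tL'\|_2)$ to the first integral and $\mathcal{O}(\sigma)$ to the second. In the range $\tau>\sigma$, replacing $\tL$ by $L$ costs $\mathcal{O}(\sigma\delta)$. Hence $\arg G(y_k)=-\Phi_\sigma(y_k)+\mathcal{O}(\delta)$.
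\end{proof}

\subsection{The polynomial and the remainder}
The next statement is exact, and it contains the only use of the factorization in the equation.

\begin{proposition}\label{prop:reduction}
There are a polynomial $P=cy^{J+1}-py^J+\cdots$ and a function $\psi\in L^2_-$ such that
\begin{gather}
(h'-\epsilon D)f=F+\psi,\qquad F:=GP-ch',\label{eq:reduced}\\
2tc\,u(t,x;\epsilon)=c\Big(x+\sum_ky_k\Big)-2\Re p .\label{eq:recover}
\end{gather}
With $N:=\|P\|\ge c$, they satisfy
\begin{equation}\label{eq:bounds}
\|F\|_\infty\le CN,\qquad\|F'\|_2\le C\delta\sigma^{-1/2}N,\qquad\|\psi\|_2\le C\delta\sigma^{3/2}M .
\end{equation}
\end{proposition}

\begin{proof}
Let $d:=h'(1-\ee^{\tL-L})$. This function is supported in $\{\rho\le\sigma\}$, so $\|d\|_2\le C\delta\sigma^{3/2}$. We have $h'=QE\overline E/(2t(1+y^2)^J)+d$. Dividing \eqref{eq:main} by $E$ gives
\begin{equation}\label{eq:divided}
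E^{-1}n=\frac{Q\,\overline E\,m}{2t(1+y^2)^J}+\ii\epsilon m'+E^{-1}dm+\ii\epsilon\,bm' .
\end{equation}
By Lemma~\ref{lem:E}(a), $yb+\beta_-$ is in $L^2$, and its spectrum lies in $(-\infty,0]$. The definition of $n$ therefore shows that
\begin{equation}\label{eq:e1}
E^{-1}n=\frac c{2t}\,(y-x-\beta_-+2t\lambda)+e_1,\qquad e_1\in L^2_- .
\end{equation}
Put
\begin{equation}\label{eq:e}
e:=\Pi_-(E^{-1}dm)+\ii\epsilon\big[(\Pi_-(bm))'-\Pi_-(b'm)\big]\in L^2_- .
\end{equation}
By Lemma~\ref{lem:Hankel} and \eqref{eq:E}, $\|e\|_2\le C\delta\sigma^{3/2}M$.

We integrate \eqref{eq:divided} against $\phi=(y-\ii)^J(y+\ii)^{-J}\phi_1$, where $\widehat{\phi_1}\in C_c^\infty(0,\infty)$. Both $\phi$ and $\phi Q(1+y^2)^{-J}=\phi_1Q(y+\ii)^{-2J}$ are Schwartz functions with spectrum in $[\xi_0,\infty)$ for some $\xi_0>0$. Hence the first two terms on the right of \eqref{eq:divided} contribute nothing, and neither does the affine term in \eqref{eq:e1}. Writing $bm'=(bm)'-b'm$, we obtain $\int\phi\,(e_1-e)=0$.

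These functions $\phi$ are dense in the subspace of $L^2_+$ consisting of functions that vanish to order $J$ at $\ii$. By Cauchy's formula, $e_1-e$ is a linear combination of $(y-\ii)^{-1},\dots,(y-\ii)^{-J}$. Therefore $n=GP+\psi$, where $\psi:=Ee\in L^2_-$ and $P$ is a polynomial with
\[
\frac{P(y)}{(y-\ii)^J}=c\,(y-x-\beta_-+2t\lambda)+\mathcal{O}(y^{-1}).
\]
This proves \eqref{eq:reduced} and the bound on $\psi$. Comparing constant terms gives
\begin{equation}\label{eq:lambda}
2tc\lambda=c\,(x+\beta_-+\ii J)-p,
\end{equation}
and twice the real part of this identity is \eqref{eq:recover}. The bounds on $F$ follow from \eqref{eq:E} on $[-A,A]$. For $|y|>A$ they follow from Lemma~\ref{lem:E}(a) and
\[
2tF=cy(E-1)+E\,\big(P\,(y-\ii)^{-J}-cy\big)+c\,(x-2tu_0).\qedhere
\]
\end{proof}

\section{Stationary phase analysis}\label{sec:stationary}
Put $y_{-1}:=+\infty$, so that $h'>0$ exactly on the intervals $(y_{2j},y_{2j-1})$, $0\le j\le J$. We will show that $f$ is small on both sides of each of these intervals. By \eqref{eq:factor}, the stationary phase contributions of the endpoints must then cancel.

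\subsection{Convergence at regular points}\label{sec:regular}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
Choose $\Lambda=\Lambda(\epsilon)\to\infty$ so slowly that
\begin{equation}\label{eq:Lambda}
\Lambda^2\delta\to0,\qquad\Lambda^3\omega(\Lambda\sigma)\to0 .
\end{equation}
Then $\Lambda\sigma\to0$. For small $\epsilon$ the intervals $I_j:=(y_{2j}-\Lambda\sigma,\,y_{2j-1}+\Lambda\sigma)$, $0\le j\le J$, are disjoint. Their union has complement $\Omega=\{h'<0,\ \rho\ge\Lambda\sigma\}$.

\emph{Step 1: an a priori bound.} Lemma~\ref{lem:elliptic}, \eqref{eq:reduced}, \eqref{eq:bounds}, and $\|f\|_\infty\le2M$ give
\begin{equation}\label{eq:Omega}
\sigma\sup_\Omega|f|\le C\Lambda^{-1}N+C(\delta+\Lambda^{-1})\,\sigma M .
\end{equation}
Let $I$ be a subinterval of some $I_j$. We use the Cauchy-Schwarz inequality on $I\cap\{\rho<\Lambda\sigma\}$, and Lemma~\ref{lem:osc}(c) on the rest of $I$, where $h'>0$. This yields
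\begin{equation}\label{eq:psi-int}
\Big|\int_I\osc\psi\Big|\le C(\Lambda\sigma)^{1/2}\|\psi\|_2\le C\Lambda^{1/2}\delta\,\epsilon M .
\end{equation}
By Lemma~\ref{lem:osc}(b), $|\int_I\osc F|\le C\sigma N$. We integrate \eqref{eq:factor} from the left endpoint of each $I_j$, which lies in $\Omega$, and obtain
\[
\sigma M\le\sigma c+\sigma\|f\|_\infty\le CN+C(\Lambda^{1/2}\delta+\Lambda^{-1})\,\sigma M .
\]
For small $\epsilon$ the last term can be absorbed, so that
\begin{equation}\label{eq:apriori}
\sigma M\le CN .
\end{equation}
In particular $P\ne0$.

\emph{Step 2: cancellation.} Now integrate \eqref{eq:factor} over all of $I_j$, recalling that $f(+\infty)=0$. By \eqref{eq:Omega}--\eqref{eq:apriori}, the boundary terms and the integral involving $\psi$ are $o(\sigma N)$. Hence
\begin{equation}\label{eq:cancel}
\int_{I_j}\osc F=o(\sigma N),\qquad0\le j\le J .
\end{equation}
By Lemma~\ref{lem:osc}(a), the part of $I_j$ where $\rho\ge\Lambda\sigma$ contributes $\mathcal{O}((\Lambda^{-1}+\delta)\sigma N)$. For $|\tau|<\Lambda\sigma$, \eqref{eq:bounds} and \eqref{eq:Taylor} give
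\begin{gather*}
|F(y_k+\tau)-F(y_k)|\le C\Lambda^{1/2}\delta N,\\
\big|h(y_k+\tau)-h(y_k)-\tfrac12h''(y_k)\tau^2\big|\le\epsilon\Lambda^2\omega(\Lambda\sigma).
\end{gather*}
In view of \eqref{eq:Lambda}, we may freeze the amplitude and replace the phase by its quadratic approximation on this interval, at a cost $o(\sigma N)$. By Fresnel's integral, its contribution is $\mathcal{S}_k+o(\sigma N)$, where
\begin{equation}\label{eq:Sk}
\mathcal{S}_k:=\sqrt{2\pi}\,\sigma\,\frac{G(y_k)P(y_k)}{|h''(y_k)|^{1/2}}\;\ee^{-\ii h(y_k)/\epsilon-\ii(-1)^k\pi/4}.
\end{equation}
Thus \eqref{eq:cancel} says that $\mathcal{S}_0$ and the sums $\mathcal{S}_{2j}+\mathcal{S}_{2j-1}$, $1\le j\le J$, are $o(\sigma N)$.

\emph{Step 3: identification.} We insert Lemma~\ref{lem:E}(b) in \eqref{eq:Sk}, and use \eqref{eq:phases} and $-\ee^{\ii\pi/2}=\ee^{-\ii\pi/2}$. The result is
\[
[P]_0=o(N),\qquad[P]_{2j}-\ee^{-\ii(\theta_j/\epsilon+\varphi_j^\sigma)}[P]_{2j-1}=o(N).
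\]
Corollary~\ref{cor:stable} now gives
\begin{equation}\label{eq:Nc}
0<N\le Cc,
\end{equation}
and together with \eqref{eq:recover} it gives $u=\U(\uB,\theta/\epsilon+\varphi^\sigma)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(c)}]
Let $u_0\in C^1$. By the implicit function theorem, $J$ is constant and the $y_k$ are continuous on a small compact neighborhood of any point of $\{t>0\}\setminus\mathcal{C}$. On such a neighborhood the $y_k$ are uniformly separated, and \eqref{eq:basic} holds with one constant. The norm in \eqref{eq:beta} and $\|L\|_\infty$ are uniformly bounded there, and so are the constants in Corollary~\ref{cor:stable}. Both $\omega$ and the modulus of continuity of $L$ at the $y_k$ are controlled by a local modulus of continuity of $u_0'$. Hence $\delta\to0$ uniformly, a single $\Lambda(\epsilon)$ can be used, and all the estimates above are uniform.

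If $u_0'$ is locally H\"older continuous with exponent $a\in(0,1)$, then $|\ln(g(y_k-\tau)/g(y_k+\tau))|\le C\tau^a$ for small $\tau>0$. Thus $\varphi^\sigma\to\varphi^0$ locally uniformly, and so $\tuZD-\uZD\to0$ locally uniformly.
\end{proof}

\subsection{Existence of the phase corrections almost everywhere}
We use the following theorem on principal values; see \cite[Chapter 20]{Mattila} and \cite{Mas}. Let $K$ be smooth on $\R^2\setminus\{0\}$, odd, and homogeneous of degree $-1$. Let $\Gamma\subset\R^2$ be a rectifiable arc and $\mu$ a finite Borel measure. Then
\begin{equation}\label{eq:pv}
\lim_{r\to0}\int_{|Z'-Z|>r}K(Z'-Z)\,\dd\mu(Z')
\end{equation}
exists and is finite for almost every $Z\in\Gamma$ with respect to arc length.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Fix $t>0$ and put $\Delta(y,\tau):=(X(y+\tau)-X(y))/\tau$. For an integer $l\ge2$, choose $\Psi\in C_c^\infty(\R)$ with $\Psi(v)=\ln|v|$ for $1/l\le|v|\le l$. The kernel $K(\tau,v):=\Psi(v/\tau)/\tau$, extended by zero to $\tau=0$, has the required properties. Let $\Gamma$ be the graph of $X$ over $[-l,l]$, and let $\mu$ be the image on $\Gamma$ of Lebesgue measure. Then \eqref{eq:pv} exists at $Z=(y,X(y))$ for almost every $y\in(-l,l)$.

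Suppose in addition that $X'(y)$ exists and $1/l<|X'(y)|<l$. The set of $\tau$ excluded in \eqref{eq:pv} lies between two intervals centered at $0$ whose lengths have ratio tending to $1$. Since $|K(\tau,v)|\le C/|\tau|$, we may replace it by a symmetric interval. For small $\tau$ we have $\Psi(\Delta)=\ln|\Delta|$. Hence
\begin{equation}\label{eq:pv2}
\lim_{r\to0}\int_{r<|\tau|<r_0}\ln|\Delta(y,\tau)|\,\frac{\dd\tau}\tau
\end{equation}
exists for small $r_0>0$. As $l$ is arbitrary, this holds at all points with $X'(y)\ne0$ outside a null set.

The image of that null set under $X$ is null. So for almost every $x$, the point $(t,x)$ is regular and \eqref{eq:pv2} exists at every $y_k$. The difference $\ln g(y_k+\tau)-\ln|\Delta(y_k,\tau)|$ is smooth near $\tau=0$, so $\Phi_0(y_k)$ exists. Then $\tuZD-\uZD\to0$, and (b) follows from (a).
\end{proof}

\subsection{The error estimate for smoother data}
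In this subsection $u_0\in H^s$, and we may assume that $\frac72<s\le4$. Put
\[
\alpha:=\frac{2s-5}4\in\Big(\frac12,\frac34\Big],\qquad\|q\|_*:=\|q\|_\infty+\|q'\|_2 .
\]
All constants below are locally uniform in $(t,x)\notin\mathcal{C}$. They depend only on the quantities listed in the proof of part (c) and on $\|u_0\|_{H^s}$.

If $w\in H^a$ with $a\ge1$ and $w(0)=0$, then $w(y)/y=\int_0^1w'(\tau y)\,\dd\tau$ belongs to $H^{a-1}$. Indeed, $\|w'(\tau\,\cdot)\|_{H^{a-1}}\le\tau^{-1/2}\|w'\|_{H^{a-1}}$. It follows that $L$ and $yL-\beta$ belong to $H^{s-1}(\R)$. We take $\tL=L$, so that $d=0$. Since $H^{s-1}$ is an algebra, it contains $b$, $E-1$, and $y(E-1)-\beta_-$.

By \eqref{eq:Nc} we may normalize $c=1$. Then \eqref{eq:Nc}, \eqref{eq:lambda}, and \eqref{eq:apriori} give
\begin{equation}\label{eq:normalized}
N+|\lambda|+\sigma M\le C,
\end{equation}
and $F$ is bounded in $\mathbb{C}+H^{s-1}(\R)$. To improve the bound on $\psi$, we use the oscillation of $f$.

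\begin{lemma}\label{lem:negative}
For every interval $I\subset[-A,A]$,
\begin{equation}\label{eq:vdC}
\|1_I\,\ee^{\pm\ii h/\epsilon}\|_{H^{-\alpha}}\le C\sigma .
\end{equation}
Moreover, with $q:=(h'-\epsilon D)f$,
\begin{equation}\label{eq:LAP}
\|f\|_{L^2(|y|>A)}+\|f\|_{H^{-\alpha}}\le C\|q\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $r_0>0$ such that $|h''|$ is bounded below on $\{\rho\le r_0\}$. Choose $c_0>0$ with $|h'|\ge2c_0$ on $\{\rho\ge r_0\}$. For $|\xi|\le c_0/\epsilon$, the Fourier transform of $1_I\ee^{\pm\ii h/\epsilon}$ is $\mathcal{O}(\sigma)$. This follows from van der Corput's second derivative test on the first set and one integration by parts on the second. As $\alpha>\frac12$, these frequencies contribute $\mathcal{O}(\sigma)$ to the norm in \eqref{eq:vdC}. The others contribute $\mathcal{O}(\epsilon^\alpha)$ by Plancherel's theorem.

For \eqref{eq:LAP}, write $f=q/h'+\ee^{\ii h/\epsilon}V$ away from the $y_k$. By \eqref{eq:factor},
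\[
|V'|=|(q/h')'|\le C\rho^{-1}|q'|+C\rho^{-2}\|q\|_\infty .
\]
Since $V\to0$ at $\pm\infty$, Hardy's inequality gives the bound in $L^2(|y|>A)$.

It remains to estimate $f\,1_{[-A,A]}$. Integrating \eqref{eq:factor} from $+\infty$ and using Lemma~\ref{lem:osc}(b) gives $\|f\|_\infty\le C\|q\|_*/\sigma$. So $f\,1_{\{\rho<\sigma\}}$ is $\mathcal{O}(\|q\|_*)$ in $L^1$, which embeds in $H^{-\alpha}$. On each component of $[-A,A]\cap\{\rho\ge\sigma\}$, we have $\|V\|_\infty+\|V'\|_1\le C\|q\|_*/\sigma$. Writing $V$ as its value at an endpoint plus the integral of $V'$, and using \eqref{eq:vdC}, we see that $\ee^{\ii h/\epsilon}V$ contributes $\mathcal{O}(\|q\|_*)$. On the same set,
\[
\frac q{h'}=\sum_k\frac{q(y_k)}{h''(y_k)}\,\frac{1_{\{\sigma\le|y-y_k|\le r_0\}}}{y-y_k}+\mathcal{O}\big(\|q\|_*\,\rho^{-1/2}\big).
\]
The truncated kernels have uniformly bounded Fourier transforms, and $\rho^{-1/2}$ is integrable on $[-A,A]$. So this term also contributes $\mathcal{O}(\|q\|_*)$.
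\end{proof}

\begin{lemma}\label{lem:psi}
We have $f\in L^2_+$, $\|f\|_2\le C/\sigma$, and $\|\psi\|_{H^\alpha}\le C\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:q}, Lemma~\ref{lem:Hankel}, and \eqref{eq:normalized}, $\|q\|_*\le C/\sigma$. Together with \eqref{eq:LAP} and $\|f\|_\infty\le C/\sigma$, this gives the first two claims. The constant part of $m$ drops out of \eqref{eq:e}, and we find
\[
\widehat e(-\xi)=-\frac\epsilon{2\pi}\int_0^\infty\widehat b(-\xi-\xi')\,\xi'\,\widehat f(\xi')\,\dd\xi',\qquad\xi>0 .
\]
For $a,a'\ge0$, the kernel $(1+\xi)^a(1+\xi')^{a'+1}\widehat b(-\xi-\xi')$ has norm at most $C\|b\|_{H^{a+a'+3/2}}$ in $L^2((0,\infty)^2)$. Hence
\begin{equation}\label{eq:HS}
\|e\|_{H^a}\le C\epsilon\,\|b\|_{H^{a+a'+3/2}}\|f\|_{H^{-a'}} .
\end{equation}
First take $(a,a')=(1,0)$. Since $\psi=Ee$, we get $\|\psi\|_{H^1}\le C\sigma$. Then $q=F+\psi$ satisfies $\|q\|_*\le C$, and \eqref{eq:LAP} gives $\|f\|_{H^{-\alpha}}\le C$. Now take $a=a'=\alpha$ in \eqref{eq:HS}, and note that $2\alpha+\frac32=s-1$.
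\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(d)}]
For $0\le j\le J$, fix a smooth function $\chi_j$ equal to $1$ near the closure of $(y_{2j},y_{2j-1})$. We take it supported in a small neighborhood of that set, so that $h'<0$ on the compact support of $\chi_j'$. By \eqref{eq:factor} and \eqref{eq:reduced},
\begin{equation}\label{eq:smooth}
\int\chi_j\osc F=-\int\chi_j\osc\psi-\ii\epsilon\int\chi_j'\osc f .
\end{equation}
The first term on the right is $\mathcal{O}(\sigma\epsilon)$. This follows from Lemma~\ref{lem:psi}, using \eqref{eq:vdC} on $[-A,A]$ and, if $j=0$, Lemma~\ref{lem:osc}(c) on $(A,\infty)$. For $\xi\le0$, two integrations by parts bound the Fourier transform of $\chi_j'\osc$ by $C\epsilon^2(1+\epsilon|\xi|)^{-2}$. Thus $\|\Pi_-(\chi_j'\osc)\|_2\le C\epsilon^{3/2}$. By Lemma~\ref{lem:psi}, the second term is $\mathcal{O}(\epsilon^2)$.

On the left of \eqref{eq:smooth} we use a partition of unity. Away from the $y_k$, two integrations by parts give $\mathcal{O}(\epsilon^2)$. Near $y_k$ we use the variable
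\[
v=(y-y_k)W^{1/2},\qquad W:=\frac{2|h(y)-h(y_k)|}{(y-y_k)^2},\qquad\frac{\dd v}{\dd y}=\Big|\frac{h'(y)}{y-y_k}\Big|\,W^{-1/2}.
\]
By the division property above, $W$ and $\dd v/\dd y$ are positive functions of class $H^{s-1}$ near $y_k$. So the change of variables is a $C^3$ diffeomorphism, and it preserves $H^{s-1}$ because $s-1\le3$. Apart from the factor $\ee^{-\ii h(y_k)/\epsilon}$, the local integral becomes
\[
\int\ee^{\mp\ii v^2/(2\epsilon)}B(v)\,\dd v=\frac{\sigma\,\ee^{\mp\ii\pi/4}}{\sqrt{2\pi}}\int\ee^{\pm\ii\epsilon\xi^2/2}\widehat B(\xi)\,\dd\xi,
\]
with the upper sign for even $k$. Here $B$ is bounded in $H^{s-1}$, and $B(0)=F(y_k)|h''(y_k)|^{-1/2}$. Since $s-1>\frac52$, $\xi^2\widehat B$ is bounded in $L^1$. The contribution of $y_k$ is therefore $\mathcal{S}_k+\mathcal{O}(\sigma\epsilon)$, with $\mathcal{S}_k$ as in \eqref{eq:Sk}.

It follows that $\mathcal{S}_0$ and $\mathcal{S}_{2j}+\mathcal{S}_{2j-1}$ are $\mathcal{O}(\sigma\epsilon)$. By the exact form of Lemma~\ref{lem:E}(b), $P$ satisfies \eqref{eq:approx} with $\vartheta=\theta/\epsilon+\varphi^0$ and $\eta=C\epsilon$. Corollary~\ref{cor:stable} and \eqref{eq:recover} complete the proof.
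\end{proof}

\section{Convergence in $L^2$}\label{sec:L2}
We follow the scheme of \cite[Section 7]{BGGM}, which combines pointwise convergence with convergence of the norms. The obstacle noted there is that several phases may resonate. Formula \eqref{eq:trace} with $l=2$ removes it. It shows that $\U^2$ contains only harmonics $\ee^{\pm\ii\nu\cdot\vartheta}$ with all $\nu_j\ge0$, and these cannot resonate because the wavenumbers $\kappa_j$ all have the same sign.

Fix $t>0$. Let $Z_J$ be the set of $x$ such that $(t,x)$ is regular, $J(t,x)=J$, and all the $\Phi_0(y_k)$ exist. By Theorem~\ref{thm:main}(b), these sets cover almost all of $\R$. A sign change of $X-x$ persists under small changes of $x$. So $J$ is lower semicontinuous on the regular set, each $Z_J$ is measurable, and the $y_k$ are continuous on $Z_J$. In particular $\uZD$ is measurable in $x$.

Let $a:=2t\|u_0\|_\infty$, so that $|y_k-x|\le a$. By \eqref{eq:amplitude},
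\begin{equation}\label{eq:dominate}
|\uZD(t,x;\epsilon)|\le7\,u_0^\sharp(x),\qquad u_0^\sharp(x):=\sup_{|y-x|\le a}|u_0(y)| .
\end{equation}
The Sobolev inequality gives $u_0^\sharp(x)^2\le C\int_{|y-x|\le a+1}(u_0^2+u_0'^{\,2})\,\dd y$. Hence $u_0^\sharp\in L^2(\R)$.

\begin{lemma}\label{lem:RL}
Let $\nu\in\mathbb{Z}_{\ge0}^J\setminus\{0\}$ and $w\in L^1(Z_J)$. Then $\int_{Z_J}w\,\ee^{-\ii\nu\cdot\theta/\epsilon}\,\dd x\to0$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Since $y_k$ is continuous on $Z_J$ and $X'(y_k)\ne0$, the function $y_k$ is differentiable relative to $Z_J$ at each non-isolated point. The function $h$ is $C^1$ in $(y,x)$, and $h'(y_k)=0$. So the relative derivative of $x\mapsto h(y_k)$ is $(x-y_k)/(2t)=\uB_k$. Thus $\Theta:=\nu\cdot\theta$ has relative derivative $\sum_j\nu_j(\uB_{2j-1}-\uB_{2j})<0$.

It follows that $Z_J$ is a countable union of sets on each of which $|\Theta(x)-\Theta(x')|\ge|x-x'|/l$ for some integer $l$. Hence preimages of null sets under $\Theta$ are null. The image of the measure $w\,\dd x$ under $\Theta$ therefore has an integrable density, and the Riemann-Lebesgue lemma applies.
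\end{proof}

\begin{proposition}\label{prop:norm}
As $\epsilon\to0$, $\|\uZD(t,\cdot\,;\epsilon)\|_2\to\|u_0\|_2$.
\end{proposition}

\begin{proof}
At $\zeta=0$, the monic solution of \eqref{eq:conditions} is $\prod_{j=0}^J(w-R_{2j})$. Expanding $\pi_2$ in \eqref{eq:trace} in its Taylor series gives
\begin{equation}\label{eq:Usquare}
\U(R,\vartheta)^2=\sum_{k=0}^{2J}(-1)^kR_k^2+\Re\sum_{\nu\in\mathbb{Z}_{\ge0}^J\setminus\{0\}}a_\nu(R)\,\ee^{-\ii\nu\cdot\vartheta}.
\end{equation}
The coefficients $a_\nu$ are continuous and decay exponentially in $|\nu|$, uniformly on compact subsets of $\{R_0<\dots<R_{2J}\}$. Let $Z$ be a bounded measurable subset of $Z_J$ on which $\uB$ stays in such a compact set. Lemma~\ref{lem:RL} with $w=1_Z\,a_\nu(\uB)\,\ee^{-\ii\nu\cdot\varphi^0}$ gives
\[
\int_Z(\uZD)^2\,\dd x\longrightarrow\int_Z\sum_k(-1)^k(\uB_k)^2\,\dd x .
\]
Up to a null set, $\R$ is a countable disjoint union of such sets $Z$. By \eqref{eq:dominate} we may sum over them. Since $X'(y_k)$ has sign $(-1)^k$, the area formula gives
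\[
\lim_{\epsilon\to0}\|\uZD\|_2^2=\int_\R\sum_k(-1)^ku_0(y_k)^2\,\dd x=\int_\R u_0^2\,(1+2tu_0')\,\dd y=\|u_0\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L2}]
By conservation of the $L^2$ norm,
\[
\|u-\uZD\|_2^2=\|u_0\|_2^2-\|\uZD\|_2^2-2\int_\R(u-\uZD)\,\uZD\,\dd x .
\]
The functions $|u-\uZD|$ are bounded in $L^2$ and tend to zero almost everywhere, so they tend to zero weakly in $L^2$. By \eqref{eq:dominate}, the last integral is at most $7\int|u-\uZD|\,u_0^\sharp\,\dd x$ in modulus, and this tends to zero. Proposition~\ref{prop:norm} handles the other two terms.
\end{proof}

\section{Sharpness of Theorem~\ref{thm:main}}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) Let $a_l:=l!\,2^{-l^2}$ and
\[
u_0(y):=\ee^{-y^2}\sum_{l\ge1}a_l\sin(2^{l^2}y).
\]
For $0\le s<1$, the $l$th term is $\mathcal{O}(l!\,2^{-(1-s)l^2})$ in $H^s$, so $u_0\in H^s$. Fix $t>0$ and $x$. Let $X_l$ be defined like $X$, but using only the first $l-1$ terms. Its Lipschitz constant is $\mathcal{O}((l-1)!)$, and $X_l-x$ has a zero $y^{(l)}$ in a bounded interval independent of $l$. Also $\sum_{i>l}a_i=o(a_l)$. Hence, as $l\to\infty$,
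\[
X(y)-x=2ta_l\big(\ee^{-y^2}\sin(2^{l^2}y)+o(1)\big)\qquad\text{for }|y-y^{(l)}|\le\sqrt l\;2^{-l^2}.
\]
The number of sign changes on this interval tends to infinity with $l$.

(ii) Start with a datum in $C_c^\infty(\R)$ and a point $(t,x)\notin\mathcal{C}$ with $J=1$. Add to the datum the function
\[
a\,\chi(\tau)\,\frac{|\tau|}{\ln(1/|\tau|)},\qquad\tau=y-y_1,
\]
where $a>0$ is small and $\chi$ is a cutoff to a small neighborhood of $0$. This function is $C^1$. Its Fourier transform is $\mathcal{O}(\xi^{-2}/\ln|\xi|)$ at infinity, so it lies in $H^{3/2}$. The points $y_k$ and the numbers $h''(y_k)$ do not change, and
\[
\ln\frac{g(y_1-\tau)}{g(y_1+\tau)}=-\frac{2a+o(1)}{h''(y_1)\ln(1/\tau)}\qquad(\tau\downarrow0).
\]
Thus $|\varphi_1^r|\to\infty$ as $r\to0$, while $\varphi_1^r-\varphi_1^{r'}\to0$ if also $r'/r\to1$.

Given $\varphi_*$, put $\epsilon_l:=\theta_1/(2\pi l-\varphi_*)$, noting that $\theta_1>0$. The sequence $\varphi_1^{\sqrt{\epsilon_l}}$ is unbounded and its increments tend to zero. So a subsequence converges to $\varphi_*+\pi$ modulo $2\pi$. Along it, $u\to\U(\uB,\pi)$ by Theorem~\ref{thm:main}(a), whereas $\U(\uB,\theta_1/\epsilon_l+\varphi_*)=\U(\uB,0)$. These two values differ by \eqref{eq:U1}.

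(iii) Since $u_0'$ is bounded, there is a strip $0<t<t_0$ that does not meet $\mathcal{C}$ and on which $J=0$. There $\uZD=\uB_0$ solves \eqref{eq:Burgers}. Suppose that $u-\uB_0=o(\epsilon)$ locally uniformly in the strip. Then $\partial_x|D_x|u=\epsilon^{-1}(u_t+(u^2)_x)$ tends to zero in the sense of distributions. By Corollary~\ref{cor:L2} and the uniform $L^2$ bound, its limit is $\partial_x|D_x|\uB_0$. As $\uB_0(t,\cdot)\in L^2$, we conclude that $\uB_0=0$ in the strip, and hence $u_0=0$.
\end{proof}

\end{document}
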